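# Functions whose derivatives have no zeros in a half plane and a conjecture of Levin and Ostrovskii

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be holomorphic in the upper half plane, and suppose that none of $f,f',f'',\dots$ vanishes there. We show that exactly one of the following holds: $f$ extends to an entire function in the Pólya–Obrechkoff class; $f$ is an exponential that decays along the positive imaginary axis, plus a polynomial; or $f^{(n+1)}(nz)/f^{(n)}(nz)\to-1/z$. An entire function of the third kind has lower order at least $2$, and every order in $[2,\infty]$ occurs. This settles a conjecture of Levin and Ostrovskii: with the right list of elementary exceptions it is true for orders less than $2$, and it is false for every other order.

## 1. Introduction

Our subject is what can be said about a function when all of its derivatives are free of zeros in a half plane. We write $z=x+iy$ and $\mathbb C_+=\{z:y>0\}$. A *Stolz angle* is a sector $\delta\le\arg z\le\pi-\delta$ with $\delta>0$. Let $\mathcal F$ be the class of functions $f$ holomorphic in $\mathbb C_+$ such that none of $f,f',f'',\dots$ has a zero in $\mathbb C_+$. For $f\in\mathcal F$ we put
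$$
L_n=\frac{f^{(n+1)}}{f^{(n)}},\qquad F_n=\frac1{L_n}\qquad(n=0,1,2,\dots).
$$
If $f$ is entire, $M(r)$ denotes its maximum modulus on $|z|=r$, and its *lower order* is $\liminf_{r\to\infty}\log\log M(r)/\log r$.

The *Pólya–Obrechkoff class* $\mathcal{PO}$ consists of the entire functions $f\not\equiv0$ that are limits, uniformly on compact sets, of polynomials without zeros in $\mathbb C_+$. Its members have order at most $2$, and the real ones form the Laguerre–Pólya class. By the theorems of Gauss–Lucas and Hurwitz, every transcendental member of $\mathcal{PO}$ lies in $\mathcal F$.

For real entire functions the converse was conjectured by Pólya in 1914. It was proved, in a stronger form, in 1977 [6].

**Theorem (Hellerstein–Williamson).** *If $f$ is a real entire function and $f$, $f'$, $f''$ have only real zeros, then $f$ is in the Laguerre–Pólya class.*

The condition on $f'$ was later removed by Sheil-Small [13] and by Bergweiler, Eremenko and Langley [3]. Bergweiler and Eremenko [2] counted the non-real zeros of high derivatives. All of these results depend on the symmetry of $f$ about the real axis.

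Levin and Ostrovskii [9] conjectured in 1960 that the converse holds without symmetry: *apart from elementary exceptions formed from a single exponential, such as $e^{iz}$ and $e^{iz}-1$, every entire function in $\mathcal F$ belongs to $\mathcal{PO}$.* The conjecture is recalled in the recent survey of Eremenko and Sodin [4], and we know of no earlier solution. We have paraphrased it; nothing below depends on the exact list of exceptions.

The difficulty is that the hypothesis gives no direct information about the lower half plane. We get around this with an idea of Kim, Kim and Lee: when the zeros of a sequence of polynomials are confined to a half plane, convergence of the coefficients already produces an entire limit. The following is [8, Theorem 1.1], with $z$ replaced by $-z$. It improves theorems of Lindwart and Pólya [10] and of Benz [1].

**Theorem (Kim–Kim–Lee).** *Let $p_1,p_2,\dots$ be polynomials without zeros in $\mathbb C_+$. Suppose that $\lim_n p_n^{(k)}(0)$ exists for every $k$ and is not $0$ for some $k$. Then $p_n$ converges uniformly on compact subsets of $\mathbb C$ to a function in $\mathcal{PO}$.*

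We combine it with a maximum principle to characterize $\mathcal{PO}$ by data in $\mathbb C_+$ alone. Analytic continuation to the plane is part of the conclusion.

**Theorem 1.1.** *For $f\in\mathcal F$ the following are equivalent:*

1. *$f$ extends to an entire function in $\mathcal{PO}$.*
2. *$\operatorname{Im}L_n\le0$ in $\mathbb C_+$ for all $n$; that is, each $|f^{(n)}(x+iy)|$ is a non-decreasing function of $y$.*
3. *For every $\varepsilon>0$, the quantity $y|L_n(z)|$ is bounded on the set of pairs $(n,z)$ with $\operatorname{Im}L_n(z)\ge\varepsilon|L_n(z)|$.*

Our main result describes what happens when these conditions fail.

**Theorem 1.2.** *Let $f\in\mathcal F$. Then exactly one of the following holds.*

- (a) *$f$ extends to an entire function in $\mathcal{PO}$.*
- (b) *$f(z)=ce^{az}+p(z)$, where $c\ne0$, $\operatorname{Im}a>0$, and $p$ is a polynomial which is $0$ unless $\operatorname{Re}a=0$.*
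- (c) *$L_n(nz)\to-1/z$ as $n\to\infty$, uniformly on compact subsets of $\mathbb C_+$.*

*In case* (c), *$\log|f(z)|=o(|z|)$ as $z\to\infty$ in every Stolz angle. If moreover $f$ is entire, then its lower order is at least $2$.*

**Corollary.** *Let $f\in\mathcal F$ be entire. Suppose that its lower order is less than $2$, or that $\log|f(z)|$ is not $o(|z|)$ on some ray from $0$ in $\mathbb C_+$. Then $f\in\mathcal{PO}$, or $f$ has the form* (b).

The number $2$ cannot be improved, and the conjecture fails from that order on.

**Theorem 1.3.** *For every $\rho$ with $2\le\rho\le\infty$ there is an entire function of order $\rho$ that belongs to $\mathcal F$ and satisfies* (c).

**Remarks.** (i) The polynomial in (b) can have any degree, since $e^{iz}+2(z+i)^d\in\mathcal F$ for every integer $d\ge0$. (ii) The model for case (c) is $1/z$. We do not parametrize all the functions in this case.

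Several devices in the proofs come from earlier work. The Newton map $z-f/f'$ is central in [13]. Normality criteria for logarithmic derivatives are due to Schwick [12], and rescaling arguments for high derivatives appear in [2]. The description of repeated differentiation by a transport equation with straight characteristics is familiar for polynomials; see [14] and [5].

Theorem 1.1 is proved in Section 2 and Theorem 1.2 in Section 3. The examples are constructed in Section 4.

## 2. Proof of Theorem 1.1

Differentiating the definitions gives, for $f\in\mathcal F$,
$$
L_{n+1}=L_n+\frac{L_n'}{L_n},\qquad F_{n+1}(1-F_n')=F_n. \tag{2.1}
$$
The class $\mathcal F$ is preserved by differentiation. It is also preserved by the substitutions $f(z)\mapsto f(x_0+y_0z)$ with $x_0\in\mathbb R$ and $y_0>0$, which replace $L_n(z)$ by $y_0L_n(x_0+y_0z)$.

**Proposition 2.1.** *Condition* (3) *of Theorem 1.1 implies condition* (2).

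*Proof.* Suppose that (3) holds and that $\operatorname{Im}L_n(z)>0$ for some $n$ and $z$. Put
$$
\phi(w)=\operatorname{Im}w-\varepsilon|w|,\qquad K=\sup_{n,z}\,y\,\phi(L_n(z)).
$$
We fix $\varepsilon\in(0,1/2)$ so small that $K>2\varepsilon$. By (3), $K$ is finite.

Choose pairs $(n_j,z_j)$ along which the supremum is approached, and put
$$
\Lambda_j(\zeta)=y_jL_{n_j}(x_j+y_j\zeta).
$$
Then $(\operatorname{Im}\zeta)\,\phi(\Lambda_j(\zeta))\le K$ in $\mathbb C_+$. Thus on each half plane $\operatorname{Im}\zeta>\delta$ the functions $\Lambda_j$ omit a fixed open set. The values $\Lambda_j(i)$ are bounded, by (3). By Montel's theorem we may assume that $\Lambda_j$ converges locally uniformly to a holomorphic function $\Lambda$.

Write $w=\Lambda(i)$ and $w'=\Lambda'(i)$. We have $\phi(w)=K$, so $|w|\ge\operatorname{Im}w\ge K$. By (2.1),
$$
y_jL_{n_j+1}(z_j)\to w+w'/w,
$$
and therefore
$$
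\phi(w+w'/w)\le K. \tag{2.2}
$$

The differential of $\phi$ at $w$ is $h\mapsto\operatorname{Re}(bh)$, where $b=-i-\varepsilon\bar w/|w|$ and $|b|\ge1/2$. The function $(\operatorname{Im}\zeta)\phi(\Lambda(\zeta))$ has a maximum at $\zeta=i$, so
$$
K\operatorname{Im}h+\operatorname{Re}(bw'h)=0\qquad(h\in\mathbb C).
$$
Hence $bw'=iK$ and $|w'|\le2K$.

For every $h\in\mathbb C$ we have
$$
|w+h|\le|w|+\frac{\operatorname{Re}(\bar wh)}{|w|}+\frac{|h|^2}{2|w|}.
$$
Taking $h=w'/w$, we obtain
$$
\phi(w+h)\ge K+\operatorname{Re}\frac{iK}{w}-\frac{2\varepsilon K^2}{|w|^3}
\ge K+\frac{K^2}{|w|^2}\Bigl(1-\frac{2\varepsilon}{|w|}\Bigr)>K.
$$
This contradicts (2.2). ∎

**Proposition 2.2.** *Suppose that $f\in\mathcal F$ satisfies* (2) *and that $w\in\mathbb C_+$. Then $g=f'-wf$ belongs to $\mathcal F$ and satisfies* (2).

*Proof.* We have $g^{(n)}=(L_n-w)f^{(n)}$, and $w-L_n$ maps $\mathbb C_+$ into itself. So $g\in\mathcal F$. The Schwarz–Pick lemma gives
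$$
|L_n'|\le\frac{\operatorname{Im}(w-L_n)}{y}\le\frac{|L_n-w|}{y}.
$$
Consequently
$$
\operatorname{Im}\frac{g^{(n+1)}}{g^{(n)}}=\operatorname{Im}\Bigl(L_n+\frac{L_n'}{L_n-w}\Bigr)\le\frac1y .
$$
Thus $g$ satisfies (3), with the bound $1/\varepsilon$, and Proposition 2.1 applies. ∎

*Proof of Theorem 1.1.* If a polynomial $p$ has no zeros in $\mathbb C_+$, then each $|p^{(n)}(x+iy)|$ is non-decreasing for $y>0$, by the Gauss–Lucas theorem. Passing to the limit, we see that (1) implies (2). Under (2) the sets in (3) are empty, so (2) and (3) are equivalent by Proposition 2.1.

Now assume (2), and let $D=d/dz$. By Proposition 2.2 and induction,
$$
(D-w)^nf(z_0)\ne0\qquad(z_0,w\in\mathbb C_+,\ n\ge1).
$$
For fixed $z_0$, consider the polynomials
$$
p_n(\zeta)=\sum_{k=0}^n\binom nk f^{(k)}(z_0)\Bigl(\frac\zeta n\Bigr)^k
=\Bigl(\frac\zeta n\Bigr)^n\Bigl(D+\frac n\zeta\Bigr)^nf(z_0).
$$
They have no zeros in $\mathbb C_+$, because $-n/\zeta\in\mathbb C_+$ when $\zeta\in\mathbb C_+$. Also $p_n^{(k)}(0)\to f^{(k)}(z_0)\ne0$ for every $k$.

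By the theorem of Kim, Kim and Lee, $f(z_0+\zeta)$ extends to an entire function in $\mathcal{PO}$. In particular $f$ is entire. Since $\mathcal{PO}\cup\{0\}$ is closed under locally uniform convergence, letting $z_0\to0$ gives $f\in\mathcal{PO}$. ∎

## 3. Proof of Theorem 1.2

We use Miranda's theorem [11]: *the functions $F$ that are holomorphic in a given domain and satisfy $F\ne0$ and $F'\ne1$ there form a normal family.* By (2.1) it applies to all the functions $F_n$ that arise from members of $\mathcal F$. Together with Hurwitz's theorem it gives the following.

**(M)** For every compact $E\subset\mathbb C_+$ and every $\eta>0$ there is $\varepsilon>0$, independent of $f\in\mathcal F$ and of $n$, such that $\min_E|F_n|\le\varepsilon$ implies $\max_E|F_n|\le\eta$.

**Proposition 3.1.** *There are absolute constants $\varepsilon_0>0$ and $C$ with the following property. If $f\in\mathcal F$ and $\varepsilon=|F_n(z)|/y\le\varepsilon_0$, then*
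$$
\Bigl|\frac{F_n'(\zeta)}{F_n(\zeta)}\Bigr|\le\frac Cy\log\frac1\varepsilon\qquad(|\zeta-z|\le y/4), \tag{3.1}
$$
$$
\Bigl|\frac{F_{n+1}(z-F_n(z))}{F_n(z)}-1\Bigr|\le\varepsilon^{3/2}. \tag{3.2}
$$

*Proof.* We may assume that $z=i$. By (M), $-\log|F_n|$ is a positive harmonic function in $|\zeta-i|<1/2$ when $\varepsilon_0$ is small. Harnack's inequality gives (3.1).

Put $\ell=\log(1/\varepsilon)$. By (3.1), $|F_n|\le2\varepsilon$ on a disk about $i$ of radius $c/\ell$, where $c>0$ is absolute. On the disk of half this radius, $F_n'=O(\varepsilon\ell)$ and $F_n''=O(\varepsilon\ell^2)$. For small $\varepsilon_0$ that disk contains $w=i-F_n(i)$, and so
$$
\frac{F_n(w)}{F_n(i)}=1-F_n'(i)+O(\varepsilon^2\ell^2),\qquad
1-F_n'(w)=1-F_n'(i)+O(\varepsilon^2\ell^2).
$$
By (2.1), the quotient of the left sides is $F_{n+1}(w)/F_n(i)$. This proves (3.2), after decreasing $\varepsilon_0$. ∎

The *orbit* of a pair $(n,z)$ is the sequence
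$$
z_0=z,\qquad z_{k+1}=z_k-F_{n+k}(z_k),
$$
continued as long as it stays in $\mathbb C_+$. By (3.2), the step $F_{n+k}(z_k)$ changes very little while it is small compared with $\operatorname{Im}z_k$. Two orbits with different steps therefore cannot meet, and this removes the logarithm from (3.1).

**Proposition 3.2.** *There is an absolute constant $C_0\ge1$ such that, for $f\in\mathcal F$,*
$$
|F_n(z)|\le y/C_0\quad\Longrightarrow\quad|F_n'(z)/F_n(z)|\le C_0/y .
$$

*Proof.* Otherwise there is a sequence of members of $\mathcal F$, indexed by $j$, for which $F=F_0$ satisfies $F(i)\to0$ and $|F'(i)/F(i)|\to\infty$. By (M), $F\to0$ locally uniformly.

We rescale in the manner of Zalcman [15]. Let $a_j$ maximize
$$
\bigl(\tfrac12-|z-i|\bigr)\,|F'(z)/F(z)|
$$
on the disk $|z-i|\le1/2$, and put
$$
\rho_j=|F(a_j)/F'(a_j)|,\qquad \eta_j=|F(a_j)|.
$$
Then $\rho_j/(\frac12-|a_j-i|)\to0$. The derivative of $\log F(a_j+\rho_j\zeta)$ has modulus $1$ at $0$, and modulus at most $1+o(1)$ on compact subsets of $\mathbb C$. By Liouville's theorem, along a subsequence,
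$$
F(a_j+\rho_j\zeta)/F(a_j)\to e^{b\zeta},\qquad|b|=1.
$$

By (3.1), $1/\rho_j=O(\log(1/\eta_j))$. Hence $k_j=\lfloor\rho_j/\eta_j\rfloor\to\infty$, and we may assume that $k_jF(a_j)/\rho_j\to\omega$, where $|\omega|=1$. With $z=a_j+\rho_j\zeta$ we then have
$$
\frac{z-k_jF(z)-a_j}{\rho_j}\to\zeta-\omega e^{b\zeta}.
$$
The limit is transcendental, so it takes the same value at two distinct points $\zeta'$ and $\zeta''$. Necessarily $e^{b\zeta'}\ne e^{b\zeta''}$. Hurwitz's theorem gives points
$$
z'=a_j+\rho_j(\zeta'+o(1)),\qquad z''=a_j+\rho_j(\zeta''+o(1))
$$
with $z'-k_jF(z')=z''-k_jF(z'')$.

Follow the orbits of $(0,z')$ and $(0,z'')$ for $k_j$ steps. By (3.2) and induction, they stay within $O(\rho_j)$ of $a_j$, and their steps change by factors $1+O(k_j\eta_j^{3/2})=1+O(\eta_j^{1/2})$. Their end points are therefore $O(\eta_j^{1/2})$ apart.

The values of $F_{k_j}$ at the two end points are comparable to $\eta_j$, and their ratio tends to $e^{b(\zeta'-\zeta'')}\ne1$. But (3.1) shows that this ratio tends to $1$. ∎

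Combining the proposition with (M), we obtain the form in which it will be used.

**Corollary.** *For every compact $E\subset\mathbb C_+$ there is $\varepsilon_E>0$ with the following property. If $f\in\mathcal F$, $R>0$ and $|F_n|\le\varepsilon_ER$ at some point of $RE$, then $|F_n'/F_n|\le C_0/y$ on all of $RE$.*

Next we consider orbits that move away from the real axis.

**Proposition 3.3.** *Let $0<\sigma<1$. There are positive constants $\varepsilon_\sigma$ and $C_\sigma$ with the following property. Let $f\in\mathcal F$, and call a pair $(n,z)$ **rising** if*
$$
\operatorname{Im}F_n(z)<-\sigma|F_n(z)|\qquad\text{and}\qquad\varepsilon=|F_n(z)|/y<\varepsilon_\sigma .
$$
*Then the orbit of a rising pair is infinite. There is a holomorphic function $V_n$ on the open set of $z$ for which $(n,z)$ is rising, such that*
$$
F_{n+k}(z_k)\to V_n(z),\qquad z_k/k\to-V_n(z)
$$
*locally uniformly, and*
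$$
\Bigl|\frac{V_n(z)}{F_n(z)}-1\Bigr|\le C_\sigma\varepsilon^{1/2}\le\frac\sigma2. \tag{3.3}
$$

*Proof.* Put $v=F_n(z)$, and suppose that $|F_{n+l}(z_l)/v-1|\le\sigma/2$ for $l\le k$. For these $l$ we have $\operatorname{Im}z_l\ge y+l\sigma|v|/2$, and hence
$$
\varepsilon_l:=\frac{|F_{n+l}(z_l)|}{\operatorname{Im}z_l}\le\frac2{\varepsilon^{-1}+l\sigma/2}.
$$
Thus $\sum_l\varepsilon_l^{3/2}=O(\varepsilon^{1/2})$, with a constant depending only on $\sigma$. If $\varepsilon_\sigma$ is small, (3.2) shows that the supposition holds for $l=k+1$ as well. So it holds for all $l$.

The same bound on $\varepsilon_l$ gives (3.3) and the locally uniform convergence of the steps. Since $z_k=z-\sum_{l<k}F_{n+l}(z_l)$, the limit of $z_k/k$ follows. ∎

**Proposition 3.4.** *If $f\in\mathcal F$ does not satisfy* (a), *then it satisfies* (b) *or* (c).

*Proof.* By Theorem 1.1, condition (3) fails. So for some $\sigma\in(0,1)$ there are pairs with $\operatorname{Im}F_n(z)\le-2\sigma|F_n(z)|$ and with $|F_n(z)|/y$ arbitrarily small. By (3.3), one of them is a rising pair whose limiting step $V$ satisfies $\operatorname{Im}V<-\sigma|V|$.

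Let $z_n^*$ be the point of its orbit that belongs to the index $n$. Then $\operatorname{Im}z_n^*\to\infty$. For all large $n$ the pair $(n,z_n^*)$ is rising and $V_n(z_n^*)=V$.

*Case 1: some $V_m$ is not locally constant.* Choose a closed disk $B$ in its domain on which it is not constant. As $n\to\infty$, the maps $z\mapsto z_{n-m}/n$ converge to $-V_m$ uniformly on $B$. By Rouché's theorem, their images contain a fixed disk $\Delta\subset\mathbb C_+$ for all large $n$.

For $\zeta\in\Delta$, write $n\zeta=z_{n-m}$ with $z\in B$. Then
$$
F_n(n\zeta)=V_m(z)+o(1)=-\zeta+o(1),
$$
uniformly on $\Delta$. By the corollary to Proposition 3.2, with $R=n$, the functions $F_n(n\zeta)$ are locally bounded in $\mathbb C_+$. Vitali's theorem gives (c).

*Case 2: every $V_n$ is locally constant.* If $(n,z)$ is rising and $V_n(z)=V$, then (3.3) gives first $|F_n(z)|\le2|V|$ and then
$$
|L_n(z)-a|\le Ay^{-1/2},\qquad a=1/V, \tag{3.4}
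$$
with $A$ independent of $n$ and $z$. Fix $y_*$ so large that, for $y>y_*$, inequality (3.4) implies that $(n,z)$ is rising.

In the half plane $y>y_*$, consider the set of $z$ for which $(n,z)$ is rising and $V_n(z)=V$. It is open by the assumption of this case. It is relatively closed, because (3.4) passes to limit points. For all $n$ from some $n_0$ on, it contains $z_n^*$. Hence (3.4) holds for all $n\ge n_0$ and all $y>y_*$.

Put $\psi_n=L_n-a$, so that $\psi_{n+1}=\psi_n+F_n\psi_n'$ by (2.1). Let
$$
S=\sup\{(y-y_*)^{1/4}|\psi_n(z)|:\ n\ge n_0,\ y>y_*\}.
$$
This is finite by (3.4). Suppose that $S>0$. Along a maximizing sequence, $y-y_*$ stays in a compact subset of $(0,\infty)$. Translate horizontally and pass to a subsequence. Then $\psi_n$ and $F_n$ converge to functions $\psi$ and $F$ with $\operatorname{Im}F<0$, and $(y-y_*)^{1/4}|\psi|$ attains its maximum $S$ at some point $iy_0$.

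At that point $\psi'/\psi=i\kappa$, where $\kappa=1/(4(y_0-y_*))>0$. So
$$
|\psi+F\psi'|\ge|\psi|\,(1-\kappa\operatorname{Im}F)>|\psi|
$$
there. Since $\psi+F\psi'$ is the corresponding limit of $\psi_{n+1}$, this contradicts the definition of $S$.

Thus $S=0$ and $L_{n_0}\equiv a$. It follows that $f=ce^{az}+p$, with $c\ne0$ and $\operatorname{Im}a>0$. If $p\ne0$, then the derivative of $f$ of order $\deg p$ has a full arithmetic progression of zeros with difference $2\pi i/a$. This progression meets $\mathbb C_+$ unless $\operatorname{Re}a=0$. So (b) holds. ∎

Condition (c) says that $nF_n(z)$ is close to $-z$ when $|z|$ is comparable to $n$. We now show that this persists almost down to $|z|=\sqrt n$.

**Proposition 3.5.** *Suppose that $f\in\mathcal F$ satisfies* (c), *and let $1/2<\alpha<1$. Then there is a constant $A$ such that, for all large $n$,*
$$
|iy+nF_n(iy)|\le y/2 \tag{3.5}
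$$
*whenever $An^\alpha\le y\le n$.*

*Proof.* By (c), for all $n$ from some $n_1$ on, there is a least $r(n)\in[1,n]$ such that (3.5) holds for $r(n)\le y\le n$. Moreover $r(n)=o(n)$.

Suppose that $r(n)/n^\alpha$ is unbounded. Choose $N_j\to\infty$ at which it attains a new maximum, and put $R_j=r(N_j)$. Then $R_j\to\infty$, $R_j/N_j\to0$, and
$$
r(n)\le R_j(n/N_j)^\alpha\qquad(n_1\le n\le N_j).
$$
Equality holds in (3.5) for $n=N_j$ and $y=R_j$. Define
$$
\Phi_j(\tau,\zeta)=\frac{N_j}{R_j}F_n(R_j\zeta)\qquad\text{for }\tau=\frac n{N_j},
$$
and interpolate linearly in $\tau$.

Let $\tau=n/N_j$ range over a compact subset of $(0,1]$. For large $j$ we have $|i+\tau\Phi_j(\tau,i)|\le1/2$. By the corollary to Proposition 3.2,
$$
|\partial_\zeta\Phi_j|\le C_0|\Phi_j|/\operatorname{Im}\zeta
$$
on each compact subset of $\mathbb C_+$, for large $j$. So the $\Phi_j$ are locally bounded. By (2.1),
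$$
N_j\bigl(\Phi_j(\tau+N_j^{-1},\zeta)-\Phi_j(\tau,\zeta)\bigr)=\frac{\Phi_j\,\partial_\zeta\Phi_j}{1-N_j^{-1}\partial_\zeta\Phi_j}.
$$

By the Arzelà–Ascoli theorem, a subsequence converges locally uniformly on $(0,1]\times\mathbb C_+$. The limit $\Phi$ is holomorphic in $\zeta$ and satisfies
$$
\partial_\tau\Phi=\Phi\,\partial_\zeta\Phi,\qquad|\partial_\zeta\Phi|\le C_0|\Phi|/\operatorname{Im}\zeta, \tag{3.6}
$$
$$
|iy+\tau\Phi(\tau,iy)|\le y/2\qquad(y\ge\tau^\alpha). \tag{3.7}
$$
Equality holds in (3.7) for $\tau=y=1$.

By the first equation in (3.6), $\Phi$ is constant along each solution of $d\zeta/d\tau=-\Phi(\tau,\zeta)$. These solutions are therefore straight lines, which can be continued as long as they remain in $\mathbb C_+$. The quantity $\zeta+\tau\Phi$ is constant along them too. Put
$$
G(\zeta)=\zeta+\Phi(1,\zeta).
$$

We claim that $\operatorname{Im}G\le0$. If $\operatorname{Im}G(\zeta)>0$, then the line through $(1,\zeta)$ stays in a compact subset of $\mathbb C_+$ for $0<\tau\le1$, since it tends to $G(\zeta)$ as $\tau\to0$. On this line $\Phi$ is constant. But (3.7) gives $|\Phi(\tau,i)|\ge1/(2\tau)$, and then the inequality in (3.6) shows that $|\Phi(\tau,\cdot)|\to\infty$ uniformly on compact sets as $\tau\to0$. This proves the claim.

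Since $|G(i)|=1/2$, either $G$ is a non-zero real constant or $-\operatorname{Im}G$ is a positive harmonic function. In the second case we apply Harnack's inequality. In both cases, for each Stolz angle there is $c>0$ such that
$$
|G(\zeta)|\ge c/|\zeta| \tag{3.8}
$$
for all large $\zeta$ in that angle.

Now follow the line through $(\tau,i\tau^\alpha)$ forward, for small $\tau$. By (3.7), the value $g$ of $\zeta+\tau\Phi$ on it satisfies $|g|\le\tau^\alpha/2$. Its velocity $v=(i\tau^\alpha-g)/\tau$ satisfies
$$
\operatorname{Im}v\ge\tfrac12\tau^{\alpha-1},\qquad|v|\le\tfrac32\tau^{\alpha-1}.
$$
So the line stays in $\mathbb C_+$, and at time $1$ it reaches $\zeta_\tau=g+v$, where $G(\zeta_\tau)=g$. As $\tau\to0$, the points $\zeta_\tau$ tend to $\infty$ in a fixed Stolz angle, and $|\zeta_\tau|\le2\tau^{\alpha-1}$. Then (3.8) gives $\tau^\alpha\ge c\,\tau^{1-\alpha}$ for all small $\tau$. This is impossible, because $\alpha>1/2$. ∎

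*Proof of Theorem 1.2.* One of (a), (b), (c) holds, by Proposition 3.4. They exclude each other, as one sees from $L_n(in)$ for large $n$. Its imaginary part is at most $0$ in case (a), and positive in the other two cases. In case (b), $L_n$ is constant for large $n$, which is incompatible with (c).

Assume (c). We first show that $L_0(z)\to0$ as $z\to\infty$ in a Stolz angle; integration then gives $\log|f(z)|=o(|z|)$. Suppose instead that $|L_0(z_j)|\ge2\beta>0$, where $z_j\to\infty$ in such an angle. By (2.1) and Proposition 3.2,
$$
|L_{n+1}-L_n|\le C_0/y\qquad\text{wherever}\quad|L_n|\ge C_0/y.
$$
Put $n_j=\lfloor\beta y_j/(2C_0)\rfloor$. For large $j$, induction gives $|L_n(z_j)|\ge\beta$ for all $n\le n_j$. On the other hand, $z_j/n_j$ stays in a compact subset of $\mathbb C_+$, so (c) gives
$$
|L_{n_j}(z_j)|\sim n_j/|z_j|\le\beta/2.
$$
This is a contradiction.

Finally, let $f$ be entire, and let $\alpha$ and $A$ be as in Proposition 3.5. By (c),
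$$
\frac{f^{(m+1)}(i(m+1))}{f^{(m)}(im)}=L_m(im)\exp\int_{im}^{i(m+1)}L_{m+1}(z)\,dz\to\frac ie .
$$
So $|f^{(m)}(im)|\ge3^{-m}$ for all large integers $m$.

Put $n=\lfloor(m/A)^{1/\alpha}\rfloor$; then $n/m\to\infty$. By (3.5), $|L_k(im)|\ge k/(2m)$ for $m\le k\le n$. Hence
$$
|f^{(n)}(im)|\ge3^{-m}\prod_{k=m}^{n-1}\frac k{2m}\ge3^{-m}\frac{(n-1)!}{(2m)^n}.
$$
Cauchy's inequality on the circle $|z-im|=6m$ now gives $M(7m)\ge3^{n-m}/n$. Thus the lower order of $f$ is at least $1/\alpha$. Letting $\alpha\to1/2$ completes the proof. ∎

## 4. Fourier Integrals without Zeros

The examples for Theorem 1.3 arise by applying to $1/z$ the inverse of a differential operator $q(D)$, where $q$ is in the Laguerre–Pólya class. Such inverses are the subject of Hirschman and Widder's book [7]. We begin with polynomial $q$.

**Proposition 4.1.** *Let $n\ge0$ be an integer, and let $q$ be a real polynomial with only real zeros and with $q(0)\ne0$. Then*
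$$
I_q(z)=\int_0^\infty\frac{t^ne^{izt}}{q(it)}\,dt
$$
*has no zeros in $\mathbb C_+$, and $\operatorname{Im}(I_q'/I_q)>0$ there.*

*Proof.* We use induction on the degree of $q$. If $q$ is constant, then $I_q'/I_q=-(n+1)/z$, and the assertion is clear.

Let $q(s)=(s-\lambda)q_1(s)$, and put $g=I_q$, $h=I_{q_1}$ and $u=g/h$. Then $g'-\lambda g=h$, and so
$$
\Bigl(\frac{h'}h-\lambda\Bigr)u=1-u'. \tag{4.1}
$$
Integration by parts gives
$$
I_q(z)=\frac{n!}{q(0)\,(-iz)^{n+1}}+O(|z|^{-n-2})
$$
as $z\to\infty$ in any half plane $y\ge y_0>0$, and likewise for $q_1$. So $u$ tends there to the real number $-1/\lambda$.

Suppose that $\operatorname{Im}u>0$ at some point of height $y_0$. Then $\operatorname{Im}u$ attains a positive maximum on $y\ge y_0$. At a maximum point, its $x$-derivative vanishes and its $y$-derivative is at most $0$. This means that $u'$ is real and $u'\le0$ there. Since $\operatorname{Im}(h'/h)>0$, equation (4.1) gives $\operatorname{Im}u<0$ at that point, a contradiction.

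Thus $\operatorname{Im}u\le0$ in $\mathbb C_+$. By (4.1), $u$ is not a real constant, so in fact $\operatorname{Im}u<0$. Hence $g$ has no zeros, and $g'/g=\lambda+1/u$ has positive imaginary part. ∎

*Proof of Theorem 1.3.* If $\rho<\infty$, put $p=\rho/(\rho-1)$, so that $1<p\le2$. Define
$$
Q(t)=
\begin{cases}
e^{t^2}, & \rho=2,\\[3pt]
\prod_{j\ge1}\bigl(1+t^2j^{-2/p}\bigr), & 2<\rho<\infty,\\[3pt]
\prod_{j\ge2}\bigl(1+t^2j^{-2}\log^2j\bigr), & \rho=\infty,
\end{cases}
$$
and
$$
f(z)=\int_0^\infty\frac{e^{izt}}{Q(t)}\,dt .
$$

In each case $Q$ is a pointwise limit of finite products $\prod(1+t^2/a_j^2)$ with $a_j>0$. These products are at least $1$, and they have the form $q(it)$ with $q$ as in Proposition 4.1. By dominated convergence, $i^{-n}f^{(n)}$ is a locally uniform limit in $\mathbb C_+$ of the corresponding functions $I_q$. It is positive on the positive imaginary axis. By Hurwitz's theorem it has no zeros in $\mathbb C_+$, so $f\in\mathcal F$.

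If $\rho<\infty$, then $\log Q(t)$ lies between two positive multiples of $t^p$ for large $t$. For $p<2$, the lower bound comes from the factors with $j\le t^p$, and the upper bound comes from comparison with $\int_0^\infty\log(1+t^2x^{-2/p})\,dx$.

If $\rho=\infty$, counting the factors that are at least $2$ shows that $\log Q(t)/t\to\infty$. Also $\log Q(t)=O(t^s)$ for every $s\in(1,2]$, because $\log(1+x^2)=O(x^s)$ for $x>0$ and $\sum(\log j/j)^s<\infty$.

Hence $f$ is entire in all cases, and
$$
M(r)=f(-ir)=\int_0^\infty e^{rt-\log Q(t)}\,dt .
$$
It follows that the order of $f$ is $p/(p-1)=\rho$ when $\rho<\infty$, and is infinite otherwise.

Since $f(iy)$ is strictly decreasing, (a) fails, by Theorem 1.1. Since the order exceeds $1$, (b) fails. By Theorem 1.2, $f$ satisfies (c). ∎

**Remark.** For $\rho=2$ the function $f$ is a rescaled complex error function. Its derivatives are expressed by parabolic cylinder functions of negative index, for which the absence of zeros in a half plane is classical.
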